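\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\CR}{\mathcal R}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\sgn}{\operatorname{sgn}}
\title{Singular minimizers of the fractional perimeter\\ via the Caffarelli--Silvestre extension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove, for every $s\in(0,1)$, that the Simons cone
$$\CC=\{(x,y)\in\R^m\times\R^m:\ |x|>|y|\}$$
minimizes the fractional $s$-perimeter if and only if $2m\ge 8$. In these dimensions each side of the cone is foliated by smooth minimizers. Minimality comes from a sign estimate for the Caffarelli--Silvestre extensions of a family of homogeneous barriers. The minimizers which lie on one side of the cone are then studied by means of an energy and a limit set.
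\end{abstract}

\noindent{\it AMS Subject Classification:} 49Q05, 53A10, 35R11, 35B40.\smallskip

\noindent{\it Keywords:} Nonlocal minimal surface; Simons cone; Isolated singularity; Extension; Calibration; Limit set.

\tableofcontents

\section{Introduction}

The regularity theory of area minimizing hypersurfaces turns on one example. Let $N=2m$, write $X=(x,y)\in\R^m\times\R^m$, and put
$$\CC=\{X:|x|>|y|\},\qquad Q(X)=|x|^2-|y|^2,\qquad F(X)=|x|^4-|y|^4 .$$
Simons \cite{Si} proved that minimizing cones are flat up to dimension $7$ and that $\partial\CC$ is stable when $N\ge8$. Bombieri, De Giorgi and Giusti \cite{BDG} showed that $\CC$ is then a minimizer, so that singularities do occur. Hardt and Simon \cite{HS} foliated each side of any minimizing cone with an isolated singularity by smooth minimizers. Later, De Philippis and Paolini \cite{DP} found a short proof of the minimality of $\CC$, based on the sign of the mean curvature of the level sets of $F$.

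The fractional theory was founded by Caffarelli, Roquejoffre and Savin \cite{CRS}. For $s\in(0,1)$, a measurable set $E\subset\R^N$ and a ball $B$, let
\begin{equation}\label{per}
\Per(E;B)=\frac12\iint_{\R^{2N}\setminus(B^c\times B^c)}\frac{|\chi_E(X)-\chi_E(Y)|}{|X-Y|^{N+s}}\,dXdY .
\end{equation}
We call $E$ a {\it minimizer} if $\Per(E;B)\le\Per(E';B)$ for every ball $B$ and every $E'$ with $E\triangle E'\subset B$. Sets which differ by a null set are identified. Minimizers are smooth outside a closed set of dimension at most $N-3$ \cite{CRS,SV,BFV}. When $s$ is close to $1$, Caffarelli and Valdinoci \cite{CaV} lowered this bound to $N-8$.

Examples in the opposite direction have been lacking. The cone $\CC$ has zero nonlocal mean curvature by symmetry, and it is expected to be a minimizer for $N\ge8$; see the discussion in \cite{FS}. D\'avila, del Pino and Wei \cite{DDW} reduced the stability of the nonlocal Lawson cones to an inequality between two integrals. Evaluating these numerically, they found stability for $N=7$ and instability for $N\le6$ when $s$ is small. Felipe-Navarro and Sanz-Perela \cite{FS} proved that $\CC$ is stable for all $s$ when $N\ge14$. These results concern stability only, and we know of no earlier proof that a singular cone minimizes \eqref{per}, for any $N$ and $s$.

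Our first result decides the question for the Simons cone in all dimensions and for all orders.\medskip

\noindent{\bf Theorem A} {\it Let $s\in(0,1)$ and $N=2m$.\smallskip

\noindent 1- If $m\ge4$, then $\CC$ is a minimizer. Moreover $\Per(E;B)>\Per(\CC;B)$ whenever $E\triangle\CC\subset B$ has positive measure.\smallskip

\noindent 2- If $m\le3$, then $\CC$ is not a minimizer.}\medskip

By taking products with $\R^{N-8}$ we obtain, for every $N\ge8$ and every $s$, a minimizer whose singular set has dimension $N-8$. In particular the bound of \cite{CaV} is optimal.

The limit set argument of Section 5 resembles the one by which Chen and V\'eron \cite{ChV} analyse the isolated singularities of fractional Emden equations. They lift the problem to a half-space with the Poisson kernel of \cite{CS} and prove pointwise estimates on the lifted function. They then use an energy in the variable $\ln r$ to confine the limit set to the self-similar solutions, which they classify. For sets, the lifting and the energy are due to \cite{CRS}, and the self-similar solutions are the cones. The lifting of $E$ is the bounded solution $u_E$ of
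\begin{equation}\label{lift}
\operatorname{div}(z^{1-s}\nabla u_E)=0\ \text{ in }\R^N\times(0,\infty),\qquad u_E(\cdot,0)=\chi_E-\chi_{E^c}.
\end{equation}

Our first step is a pointwise estimate. The nonlocal mean curvature of $E$ is a multiple of the conormal derivative of $u_E$ at $z=0$. For the level sets of $F$ and $Q$ we determine the sign of $u_E$ on the whole vertical half-line above a boundary point.\medskip

\noindent{\bf Theorem B} {\it Let $m\ge4$, $X\in\CC$, and let $Z$ be a standard Gaussian vector in $\R^N$. Then
\begin{equation}\label{median}
\mathbb P\big(F(X+Z)>F(X)\big)>\tfrac12>\mathbb P\big(Q(X+Z)>Q(X)\big).
\end{equation}
Consequently, for all $s\in(0,1)$ and $z>0$,
$$u_{\{F>F(X)\}}(X,z)>0>u_{\{Q>Q(X)\}}(X,z).$$}

The first inequality in \eqref{median} is the main new ingredient. The function $F$ is that of \cite{DP}, and the calibration which turns \eqref{median} into minimality is that of Cabr\'e \cite{Ca} and Pagliari \cite{Pa}. The relation between Gaussian medians and mean curvature is familiar from the thresholding scheme of \cite{MBO}. When $m=4$ the mean curvature of the level sets of $F$ vanishes to third order on $\partial\CC$, so the estimate leaves little room.

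The second step concerns the minimizers contained in $\CC$.\medskip

\noindent{\bf Theorem C} {\it Let $s\in(0,1)$ and $m\ge4$. If $E\subset\CC$ is a minimizer of positive measure, then $e^{-t}E\to\CC$ in $L^1_{loc}(\R^N)$ as $t\to+\infty$.}\medskip

This leads to a fractional version of the Hardt--Simon foliation.\medskip

\noindent{\bf Theorem D} {\it Let $s\in(0,1)$ and $m\ge4$. There exists an $O(m)\times O(m)$-invariant minimizer $E_*\subset\CC$ whose boundary is a $C^\infty$ hypersurface contained in $\CC$. Every ray of $\CC$ issued from the origin meets $\partial E_*$ exactly once. Thus the hypersurfaces $t\,\partial E_*$, $t>0$, are pairwise disjoint and cover $\CC$.}\medskip

Section 2 contains the lifting, the calibration and some facts on spherical means. Theorem B is proved in Section 3 and Theorem A in Section 4. Section 5 treats the limit set and the foliation, and ends with some open problems.

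\section{The lifting}

\subsection{The Poisson kernel as an average of Gaussians}

Set $\beta=\frac{N+s}2$ and
$$k_z(Y)=(|Y|^2+z^2)^{-\beta}=\frac1{\Gamma(\beta)}\int_0^\infty\tau^{\beta-1}e^{-\tau z^2}e^{-\tau|Y|^2}d\tau .$$
The Poisson kernel of \eqref{lift} is $c_{N,s}z^sk_z$ with $c_{N,s}>0$, see \cite{CS}. For $\Phi\in\{F,Q\}$ define
\begin{align*}
M_\Phi(X)&=\mathbb E\,\sgn\big(\Phi(X+Z)-\Phi(X)\big),\\
U_\Phi(X,z)&=\int_{\R^N}\sgn\big(\Phi(Y)-\Phi(X)\big)k_z(X-Y)\,dY .
\end{align*}
The level sets of $\Phi$ are null, so $u_{\{\Phi>\Phi(X)\}}(X,z)=c_{N,s}z^sU_\Phi(X,z)$. Since $\Phi$ is homogeneous,
\begin{equation}\label{sub}
U_\Phi(X,z)=\frac{\pi^{N/2}}{\Gamma(\beta)}\int_0^\infty\tau^{\frac s2-1}e^{-\tau z^2}M_\Phi(\sqrt{2\tau}\,X)\,d\tau .
\end{equation}
Hence the second assertion of Theorem B follows from the first one, which says that $M_F>0>M_Q$ in $\CC$.

\subsection{Calibration at positive height}

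We calibrate at a fixed height $z$, where the kernel is integrable, so that no principal value is needed.

\begin{lemma}\label{calib}
Let $\Phi\in\{F,Q\}$, $G=\{\Phi>\lambda\}$ and $E\triangle G\subset B$. Assume that, for all $t>0$, $M_\Phi(tX)\ge0$ if $X\in G\setminus E$ and $M_\Phi(tX)\le0$ if $X\in E\setminus G$. Then
$$\Per(E;B)\ge\Per(G;B)+\int_{E\triangle G}|U_\Phi(X,1)|\,dX .$$
\end{lemma}

\begin{proof}
Let $\Per^z$ be \eqref{per} with the kernel $k_z$. We have
$$|\chi_E(X)-\chi_E(Y)|\ge\sgn\big(\Phi(X)-\Phi(Y)\big)\big(\chi_E(X)-\chi_E(Y)\big),$$
with equality when $E=G$. Put $f=\chi_E-\chi_G$, which vanishes outside $B$. By Fubini's theorem and antisymmetry,
\begin{align*}
\Per^z(E;B)-\Per^z(G;B)&\ge\frac12\iint\sgn\big(\Phi(X)-\Phi(Y)\big)\big(f(X)-f(Y)\big)k_z(X-Y)\\
&=-\int f\,U_\Phi(\cdot,z).
\end{align*}
By \eqref{sub} and the hypothesis, the last quantity equals $\int_{E\triangle G}|U_\Phi(\cdot,z)|$ and is nonincreasing in $z$. We let $z\to0$ and use monotone convergence.
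\end{proof}

Here $\Per(G;B)<\infty$, since $G$ has locally finite classical perimeter. We write $L(A,A')=\int_A\int_{A'}|X-Y|^{-N-s}dXdY$. For any sets $E$ and $G$,
\begin{equation}\label{submod}
\Per(E\cup G;B)+\Per(E\cap G;B)+2L\big((G\setminus E)\cap B,E\setminus G\big)\le\Per(E;B)+\Per(G;B),
\end{equation}
as one sees by comparing the integrands.

\subsection{Spherical means}

For $m\ge2$, let $I(\zeta)$ be the mean value of $e^{\zeta\omega_1}$ over $\omega\in\mathbb S^{m-1}$, and let $\ell=I'/I$. Then $I''+\frac{m-1}\zeta I'=I$, and $\ell'$ is a variance. Thus, for $\zeta>0$,
\begin{equation}\label{ric}
0<\ell<1,\qquad \ell'=1-\ell^2-\frac{m-1}\zeta\,\ell>0 .
\end{equation}
If $j_k$ are the positive zeros of the Bessel function $J_{m/2-1}$, the product formula \cite[\S15.41]{Wa} gives
\begin{equation}\label{pf}
\ell(\zeta)=\sum_{k\ge1}\frac{2\zeta}{\zeta^2+j_k^2},\qquad\sum_{k\ge1}\frac2{j_k^2}=\ell'(0)=\frac1m .
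\end{equation}
Put $c=\frac{m-1}2$ and define $\delta$ by
\begin{equation}\label{delta}
\zeta\ell(\zeta)=\zeta-c+\delta(\zeta).
\end{equation}
The next bound goes back to Simpson and Spector \cite{SS}.

\begin{lemma}\label{SS}
If $m\ge4$, then $\delta(\zeta)>\delta_0(\zeta):=\sqrt{\zeta^2+3/4}-\zeta$. Furthermore
\begin{equation}\label{d0}
\frac{3/8}{1+3/(16\zeta^2)}\le\zeta\delta_0(\zeta)\le\frac38 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ric}, $w=\zeta\ell+c$ satisfies $\zeta w'=\zeta^2+c(c-1)+w-w^2$. Let $w_0=\sqrt{\zeta^2+3/4}$, so that $w(0)>w_0(0)$. Since $c(c-1)\ge\frac34$, at a first point where $w=w_0$ we would have $\zeta w'\ge w_0>\zeta w_0'$, which is impossible. Finally \eqref{d0} follows from $\zeta\delta_0=\frac34\big(1+\sqrt{1+3/(4\zeta^2)}\big)^{-1}$.
\end{proof}

\section{Estimates of the lifted barriers}

Throughout this section $m\ge4$.

\subsection{Reduction to one variable}

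Write $Z=(Z',Z'')$. If $|y|=\rho$, the random variable $|y+Z''|$ has the density
$$p_\rho(P)=c_mP^{m-1}e^{-(P^2+\rho^2)/2}I(\rho P).$$
Its distribution function $\Pi(\rho,P)$ satisfies $\partial_P\Pi=p_\rho(P)$. The divergence theorem in the ball of radius $P$ gives $\partial_\rho\Pi=-\ell(\rho P)p_\rho(P)$. For $|x|=r\ge|y|=\rho$ we have
$$g(r,\rho):=\mathbb P\big(F(X+Z)>F(X)\big)=\int_0^\infty p_r(R)\,\Pi(\rho,P)\,dR,$$
where $P=(R^4-r^4+\rho^4)_+^{1/4}$. Since $P^{-3}p_\rho(P)$ is bounded, $g$ is Lipschitz in $\rho\in[0,r]$. We differentiate, using $\partial_\rho P=\rho^3/P^3$, and then take $P$ as the variable, so that $dR=(P/R)^3dP$. This gives
\begin{equation}\label{dg}
-\partial_\rho g=\int_0^\infty\big(P^3\ell(\rho P)-\rho^3\big)\,p_\rho(P)\,p_r(R)\,R^{-3}dP .
\end{equation}
By symmetry $g(r,r)=\frac12$. It is therefore enough to show that \eqref{dg} is positive for $0<\rho<r$.

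We normalize by setting $P=\rho t$, $R=\rho h(t)$ and
$$a=\rho^2,\qquad\lambda=(r/\rho)^4-1>0,\qquad h(t)=(t^4+\lambda)^{1/4},\qquad b=h(1)=r/\rho .$$
Then \eqref{dg} is a positive multiple of $\int_0^\infty TW\,dt$, where
\begin{equation}\label{TW}
T(t)=t^3\ell(at)-1,\qquad W(t)=t^{m-1}h^{m-4}e^{-a(t^2+h^2)/2}I(at)\,I(abh).
\end{equation}
Notice that $h>t$, $b>1$, and $h'=q^3$ with $q=t/h\in(0,1)$. The function $h$ is convex.

\subsection{Small radii}

\begin{proposition}\label{small}
If $0<a\le\frac{m+2}2$, then $\int_0^\infty TW\,dt>0$.
\end{proposition}

\begin{proof}
We compare $W$ with $W_0(t)=t^{m-1}e^{-at^2}I(at)^2$.\smallskip

\noindent{\it Step 1: $W/W_0$ is nondecreasing.} Since $m\ge4$ and $b\,\ell(abh)\ge\ell(ah)$,
$$\Big(\ln\frac W{W_0}\Big)'\ge at^3\left(\frac{t-\ell(at)}{t^3}-\frac{h-\ell(ah)}{h^3}\right).$$
By \eqref{pf},
$$\frac{t-\ell(at)}{t^3}=\frac{1-a/m}{t^2}+\sum_{k\ge1}\frac{2a^3}{j_k^2\,(a^2t^2+j_k^2)} .$$
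This is decreasing in $t$ because $a\le m$. As $h>t$, the claim follows.

The function $T$ is increasing and vanishes at some $t_0>0$. Therefore
$$\int_0^\infty TW\,dt\ge\frac{W(t_0)}{W_0(t_0)}\int_0^\infty TW_0\,dt .$$

\noindent{\it Step 2: computation of the last integral.} For $v\in\R^m$, $I(\rho|v|)^2$ is the mean of $e^{\rho v\cdot(\omega+\omega')}$ over $\omega,\omega'\in\mathbb S^{m-1}$. Integrating against $e^{-|v|^2}$ we find
$$J(a):=\int_0^\infty P^{m-1}e^{-P^2}I(\sqrt aP)^2dP=\tfrac12\Gamma(\tfrac m2)\,e^{a/2}I(a/2).$$
By scaling, $\int_0^\infty P^{m+1}e^{-P^2}I(\rho P)^2dP=\frac m2J+aJ'$. Differentiating this in $\rho$, we obtain
\begin{align*}
\rho^{m+3}\int_0^\infty TW_0\,dt&=\int_0^\infty\big(P^3\ell(\rho P)-\rho^3\big)P^{m-1}e^{-P^2}I(\rho P)^2dP\\
&=\rho\Big(aJ''+\frac{m+2}2J'-aJ\Big).
\end{align*}
With $\ell_0=\ell(a/2)$ we have $J'/J=\frac12(1+\ell_0)$ and $aJ''/J=\frac a2(1+\ell_0)-\frac{m-1}2\ell_0$. The last expression is thus
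$$\frac{\rho J}4\Big((m+2-2a)(1-\ell_0)+6\ell_0\Big)>0 .\qedhere$$
\end{proof}

\subsection{Large radii}

For large $a$ the weight $W$ concentrates at $t=1$, where $T$ vanishes to leading order. We shall add to $TW$ an exact derivative which makes it pointwise positive, as in Stein's integration by parts. Let
$$S(t)=t^2+t+1,\qquad\sigma(t)=\frac{h(t)-b}{t-1}=\frac{(t+1)(t^2+1)}{(h+b)(h^2+b^2)},\qquad\kappa=h'\sigma .$$
Both $\sigma$ and $\kappa$ take their values in $(0,1)$. The dependence on $\lambda$ is controlled by the following inequality.

\begin{lemma}\label{alg}
For all $t>0$ and $\lambda>0$,
$$\Delta:=\frac{h''}{2h'}-\frac{\kappa'}{1+\kappa}\ \ge\ -\frac{1-\kappa}2\,\frac{S'}S .$$
\end{lemma}

\begin{proof}
Since $\kappa'/\kappa=h''/h'+\sigma'/\sigma$, $h''\ge0$ and $\kappa<1$, we have $\Delta\ge-\frac\kappa{1+\kappa}\frac{\sigma'}\sigma$. Also $\frac{1-\kappa^2}{2\kappa}=\sinh(-\ln\kappa)\ge-\ln\kappa$. Hence it suffices to prove
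\begin{equation}\label{logk}
\frac{S(t)}{S'(t)}\,\frac{\sigma'}\sigma\le-\ln\kappa .
\end{equation}
Both sides vanish for $\lambda=0$, and we compare their derivatives in $\lambda$ at fixed $t$. From $\partial_\lambda h=\frac14h^{-3}$ and $\partial_\lambda b=\frac14b^{-3}$ we get
$$\partial_\lambda\ln h'=-\frac3{4h^4},\qquad\partial_\lambda\ln\sigma=-\frac14\Big(\frac1{hb^3}+\frac1{h^2b^2}+\frac1{h^3b}\Big).$$
With $\tau=h/b$ it follows that
$$-\partial_\lambda\ln\kappa=\frac{\tau^3+\tau^2+\tau+3}{4h^4},\qquad\partial_\lambda\frac{\sigma'}\sigma=\frac{h'}b\,\frac{\tau^2+2\tau+3}{4h^4}.$$
The function
$$(h,b)\mapsto\frac{h^3(h^2+hb+b^2)}{2h+b}=h^3b\,\frac{S(\tau)}{S'(\tau)}$$
is increasing in each variable. Comparing it with its value at $(t,1)$ gives
$$\frac{h'}b\,\frac{S(t)}{S'(t)}\le\frac{S(\tau)}{S'(\tau)} .$$
Finally,
$$S'(\tau)(\tau^3+\tau^2+\tau+3)-S(\tau)(\tau^2+2\tau+3)=\tau(\tau-1)^2(\tau+2)\ge0 .$$
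This proves \eqref{logk}.
\end{proof}

\begin{proposition}\label{large}
If $a\ge\frac{m+2}2$, then $\int_0^\infty TW\,dt>0$.
\end{proposition}

\begin{proof}
Put $\mu=\frac{m-4}2\ge0$. Then $c=\frac32+\mu$, $a\ge3$ and $a-c\ge\frac32$. We write $\delta_0$ for $\delta_0(at)$.\smallskip

\noindent{\it Step 1: integration by parts.} From \eqref{TW} and \eqref{delta},
$$\frac{W'}W=-a\big(t-1+h'(h-b)\big)+\frac{c+\delta(at)}t+\Big(\mu-\frac32+\delta(abh)\Big)\frac{h'}h .$$
We have $\frac32\big(\frac1t-\frac{h'}h\big)=\frac{h''}{2h'}$ and $\frac{h'}h=\frac{q^4}t$. Lemma \ref{SS} then yields
\begin{equation}\label{WW}
\begin{aligned}
\frac{W'}W&\ge-a(1+\kappa)(t-1)+\frac{h''}{2h'}+\frac{\mu(1+q^4)+\delta_0}t,\\
a^2T&>a^2(t^3-1)-act^2+at^2\delta_0 .
\end{aligned}
\end{equation}
Define
$$\psi=aS-ct-\tfrac12=at^2+(a-c)t+a-\tfrac12>0,\qquad\CR=a^2T+\frac1W\Big(\frac{\psi W}{1+\kappa}\Big)' .$$
Since $\psi W$ tends to $0$ at $0$ and at $\infty$, we have $a^2\int TW=\int\CR W$. We claim that $\CR>0$. By \eqref{WW} and $t^3-1=(t-1)S$,
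$$\CR>a(t-1)(ct+\tfrac12)-act^2+at^2\delta_0+\frac1{1+\kappa}\Big(\psi'+\psi\Delta+\frac\psi t\big(\mu(1+q^4)+\delta_0\big)\Big).$$
By Lemma \ref{alg} and $ct+\frac12\ge\frac{3t+1}2$,
$$\psi'+\psi\Delta\ge\frac{1+\kappa}2\,aS'-c+(1-\kappa)\frac{(3t+1)(2t+1)}{4S}.$$
Moreover $(t-1)(ct+\frac12)-ct^2+\frac12S'=-\mu t$. Collecting the terms, we obtain $(1+\kappa)\CR>\CR_0+\mu\CR_1$, where
\begin{align*}
\CR_0&=(1+\kappa)at^2\delta_0+\frac{\delta_0}t\Big(aS-\frac{3t+1}2\Big)-\frac32+(1-\kappa)\frac{(3t+1)(2t+1)}{4S},\\
\CR_1&=\frac\psi t(1+q^4)-(1+\kappa)at-1-\delta_0 .
\end{align*}

\noindent{\it Step 2: $\CR_1>0$.} If $t\ge1$, convexity gives $\sigma\le h'$, so $\kappa\le q^6\le q^4$. If $t\le1$, then $\kappa-q^4\le q^3-q^4\le\frac14$. In both cases $(\kappa-q^4)at\le\frac a{4t}$. Also $\delta_0\le\frac1{8t}$ by \eqref{d0}. Hence
\begin{align*}
\CR_1&\ge(q^4-\kappa)at+(a-c-1)+\frac{a-\frac12}t-\delta_0\\
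&\ge\frac12+\Big(\frac{3a}4-\frac58\Big)\frac1t>0 .
\end{align*}

\noindent{\it Step 3: $\CR_0\ge0$.} Set $V_\kappa=(1+\kappa)t+1+\frac1{2t}+\frac3{4t^2}$. Since $a\ge3$,
$$(1+\kappa)t+\frac1{at^2}\Big(aS-\frac{3t+1}2\Big)\ge V_\kappa+\frac1{12t^2}\ge\min\{V_\kappa,4\}\Big(1+\frac1{48t^2}\Big).$$
By \eqref{d0}, $at\delta_0\ge\frac38\big(1+\frac1{48t^2}\big)^{-1}$. Therefore
\begin{equation}\label{R0}
\CR_0\ge\frac38\min\{V_\kappa,4\}-\frac32+(1-\kappa)\frac{(3t+1)(2t+1)}{4S}.
\end{equation}
For fixed $t$ the right-hand side is concave in $\kappa$, so we need only check $\kappa=1$ and $\kappa=0$.

The inequalities $t^{-1}\ge2-t$ and $t^{-2}\ge3-2t$ give $V_1\ge\frac{17}4$, which settles $\kappa=1$. If $\kappa=0$ and $t\le\frac14$, then $V_0\ge4$. If $\kappa=0$ and $t\ge\frac14$, the last term of \eqref{R0} is at least $\frac12$, while the arithmetic-geometric mean inequality gives
$$V_0\ge1+t+\frac3{4t^2}\ge1+3\Big(\frac3{16}\Big)^{1/3}>\frac83 .$$
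In each case $\CR_0\ge0$.
\end{proof}

\subsection{Hyperboloids}

\begin{proposition}\label{hyp}
If $Q(X)>0$, then $M_Q(X)<0$.
\end{proposition}

\begin{proof}
The characteristic function of $\frac12\big(Q(X+Z)-Q(X)\big)$ is
$$\varphi(\tau)=(1+\tau^2)^{-m/2}\exp\Big(-\frac{|X|^2\tau^2+iQ(X)\tau^3}{2(1+\tau^2)}\Big).$$
With $\xi=\tau^3/(1+\tau^2)$, the inversion formula gives
$$M_Q(X)=\frac2\pi\int_0^\infty\frac{\operatorname{Im}\varphi(\tau)}\tau\,d\tau=-\frac2\pi\int_0^\infty\frac{|\varphi(\tau)|}{\tau\xi'(\tau)}\,\sin\Big(\frac{Q(X)\,\xi}2\Big)\,d\xi .$$
Here $|\varphi|$ is decreasing and $(\tau\xi')'=\tau^2(\tau^4+2\tau^2+9)(1+\tau^2)^{-3}>0$. The last integral is thus the sine transform of a positive decreasing function of $\xi$, and it is positive.
\end{proof}

\noindent{\bf Proof of Theorem B.} By Propositions \ref{small} and \ref{large}, $g(r,\cdot)$ is strictly decreasing on $[0,r]$. Hence $g(r,\rho)>g(r,r)=\frac12$ for $\rho<r$. The second inequality in \eqref{median} is Proposition \ref{hyp}, and \eqref{sub} gives the assertion on the liftings.\qed

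\section{Self-similar minimizers}

\subsection{Dimensions at least eight}

\noindent{\bf Proof of Theorem A-1.} By Theorem B, $M_F>0$ in $\CC$. Exchanging $x$ and $y$ shows that $M_F<0$ in $\{|x|<|y|\}$. Lemma \ref{calib} with $\Phi=F$ and $\lambda=0$ gives
$$\Per(E;B)\ge\Per(\CC;B)+\int_{E\triangle\CC}|U_F(X,1)|\,dX$$
whenever $E\triangle\CC\subset B$. By \eqref{sub}, $U_F(\cdot,1)\ne0$ outside $\partial\CC$.\qed\medskip

\noindent{\bf Remark.} The same calibration applies to each Gaussian kernel separately. Hence, for $m\ge4$, $\CC$ minimizes the nonlocal perimeter of every kernel $k(Y)=\int_0^\infty e^{-\tau|Y|^2}d\nu(\tau)$ with $\nu\ge0$ and $\int\min\{1,|Y|\}\,k(Y)\,dY<\infty$.\medskip

The two families of barriers have the following one-sided properties.

\begin{corollary}\label{onesided}
Let $m\ge4$ and $\lambda>0$.\smallskip

\noindent 1- If $G=\{F>\lambda\}$ and $G\setminus E\subset B$, then $\Per(E\cup G;B)\le\Per(E;B)$.\smallskip

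\noindent 2- If $H=\{Q>\lambda\}$ and $A\subset B\setminus H$, then $\Per(H\cup A;B)\ge\Per(H;B)$. The inequality is strict if $|A\cap\CC|>0$.
\end{corollary}

\begin{proof}
Lemma \ref{calib} gives $\Per(E\cap G;B)\ge\Per(G;B)$, and the first assertion follows from \eqref{submod}. For the second one, \eqref{submod} and the minimality of $\CC$ give
$$\Per(H\cup A;B)\ge\Per\big(H\cup(A\cap\CC);B\big).$$
We then apply Lemma \ref{calib} with $\Phi=Q$.
\end{proof}

\subsection{Dimensions at most six}

\noindent{\bf Proof of Theorem A-2.} The case $m=1$ is covered by \cite{SV}, where it is shown that the only nontrivial minimizing cones in $\R^2$ are half-planes. Let $m\in\{2,3\}$ and suppose that $\CC$ is a minimizer. Let $\Sigma=\partial\CC\setminus\{0\}$, with unit normal $\nu$. The second variation formula \cite{DDW,F5} gives, for all $\phi\in C_c^\infty(\Sigma)$,
\begin{equation}\label{stab}
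\iint_{\Sigma\times\Sigma}\frac{(\phi(X)-\phi(Y))^2-|\nu(X)-\nu(Y)|^2\phi(X)^2}{|X-Y|^{N+s}}\ge0 .
\end{equation}

\noindent{\it Step 1: the logarithmic variable.} As in \cite{DDW}, we test with the Hardy exponent $\gamma=m-1-\frac s2$, taking $\phi=|X|^{-\gamma}\eta(\ln|X|)$ with $\eta\in C_c^\infty(\R)$. Put $\tau=\ln(|X|/|Y|)$ and $w=X\cdot Y/(|X||Y|)$. On $\Sigma$ we have
$$\nu(X)\cdot\nu(Y)=w,\qquad|X-Y|^2=2|X||Y|(\cosh\tau-w).$$
The angular variable $w$ is distributed as $\frac12(\omega_1+\omega_1')$, with $\omega,\omega'$ independent and uniform on $\mathbb S^{m-1}$. Denote the corresponding mean by $\langle\cdot\rangle$. After symmetrization, \eqref{stab} reads
$$\int_\R\Big\langle\frac{\|\eta-\eta(\cdot-\tau)\|_2^2-2(1-w\cosh\gamma\tau)\|\eta\|_2^2}{(\cosh\tau-w)^\beta}\Big\rangle\,d\tau\ge0 .$$
Both terms are absolutely integrable because $s<1$ and $\gamma<\beta$. Replacing $\eta(t)$ by $\eta(\varepsilon t)$ and letting $\varepsilon\to0$, we get
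$$\int_\R\big\langle(1-w\cosh\gamma\tau)(\cosh\tau-w)^{-\beta}\big\rangle\,d\tau\le0 .$$
We write $(\cosh\tau-w)^{-\beta}$ as a Laplace transform and use
$$\langle e^{kw}\rangle=I(\tfrac k2)^2,\qquad\langle we^{kw}\rangle=I(\tfrac k2)^2\ell(\tfrac k2),\qquad\int_\R e^{-k\cosh\tau}\cosh\gamma\tau\,d\tau=2K_\gamma(k),$$
where $K_\gamma$ is the Macdonald function. Since $K_\gamma\le K_{m-1}$, we obtain
\begin{equation}\label{KK}
\int_0^\infty k^{\beta-1}I(\tfrac k2)^2K_{m-1}(k)\,D(k)\,dk\le0,\qquad D(k):=\frac{K_0(k)}{K_{m-1}(k)}-\ell(\tfrac k2).
\end{equation}

\noindent{\it Step 2: \eqref{KK} is false.} The function
$$\sqrt k\,e^kK_0(k)=\int_0^\infty e^{-v}v^{-1/2}(2+v/k)^{-1/2}dv$$
is increasing, so $K_1/K_0<1+\frac1{2k}$. If $m=2$, \eqref{ric} gives $2(1-\ell)>\ell/\zeta$, that is $\ell(\frac k2)<\frac k{k+1}$. Thus $D>0$, which contradicts \eqref{KK}.

If $m=3$, then $K_2=K_0+\frac2kK_1\le(1+\frac1k)^2K_0$ and $\ell(\frac k2)=1-\frac2k+\frac2{e^k-1}$. Hence
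$$D(k)\ge\frac{3k+2}{k(k+1)^2}-\frac2{e^k-1}.$$
Using $e^k-1\ge k+\frac{k^2}2+\frac{k^3}6$ we see that $D\ge0$ for $k\ge\frac13$. For $k\ge4$ we have $k^2D\ge2-\frac{2k^2}{e^k-1}\ge1$. For all $k$, \eqref{pf} gives $D\ge-\frac k6$.

The weight in \eqref{KK} is $4k^{s/2}\sinh^2(\frac k2)K_2(k)$. It is at most $3$ on $(0,\frac13)$, because $k^2K_2\le2$. It is at least $k^{-1/2}$ on $(4,\infty)$, because $K_2\ge K_{1/2}=\sqrt{\pi/(2k)}\,e^{-k}$. The integral in \eqref{KK} is therefore at least
$$-\int_0^{1/3}\frac k2\,dk+\int_4^\infty k^{-5/2}dk=-\frac1{36}+\frac1{12}>0,$$
a contradiction.\qed

\section{Minimizers on one side of the cone}

From now on $m\ge4$. We denote by $\partial E$ the set of points all of whose neighbourhoods meet both $E$ and $E^c$ in positive measure. We use the following known facts. Unless another reference is given, they are proved in \cite{CRS}.

\begin{enumerate}
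\item[(a)] If $\Per(E;B)\le\Per(E';B)$ for all $E'\subset E$ with $E\setminus E'\subset B$, then $|E\cap B_r(X)|\ge c_1r^N$ for $X\in\partial E$ and $B_r(X)\subset B$, with $c_1=c_1(N,s)>0$. For a minimizer this applies to both $E$ and $E^c$. The class of minimizers is compact in $L^1_{loc}$.

\item[(b)] The energy $\mathcal I[E]=\int_{\{|X|^2+z^2<1,\ z>0\}}z^{1-s}|\nabla u_E|^2dXdz$ is bounded and continuous on the class of minimizers. If $0\in\partial E$, then $t\mapsto\mathcal I[e^{-t}E]$ is nondecreasing, and it is constant only if $E$ is a cone.

\item[(c)] If a minimizer $E$ has an exterior tangent ball at $X\in\partial E$, then
$$\liminf_{\varepsilon\to0}\int_{|Y-X|>\varepsilon}\frac{\chi_E(Y)-\chi_{E^c}(Y)}{|X-Y|^{N+s}}\,dY\ge0 .$$
In particular this principal value vanishes at smooth boundary points. Consequently two minimizers $E\subset E'$ coincide as soon as $\partial E$ contains a smooth point of $\partial E'$.

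\item[(d)] The set $E\times\R$ is a minimizer if and only if $E$ is. Nontrivial minimizing cones in $\R^2$ are half-planes \cite{SV}. If a tangent cone of a minimizer $E$ at $X$ is a half-space, then $\partial E$ is $C^\infty$ near $X$ \cite{CRS,BFV}.
\end{enumerate}

\subsection{The energy and the limit set}

We first classify the self-similar minimizers which can occur as limits.

\begin{proposition}\label{cones}
The only minimizing cone $\CC'\subset\CC$ of positive measure with vertex $0$ is $\CC$.
\end{proposition}

\begin{proof}
If $\partial\CC'$ meets $\partial\CC\setminus\{0\}$, then $\CC'=\CC$ by Theorem A and (c). Otherwise $Q(X)\ge\varepsilon|X|^2$ on $\CC'$ for some $\varepsilon>0$. Let $H=\{Q>1\}$. The set $\CC'\setminus H$ is then contained in a ball $B$, and it has positive measure. Corollary \ref{onesided} gives $\Per(H\cup\CC';B)>\Per(H;B)$. By \eqref{submod}, $\Per(\CC'\cap H;B)<\Per(\CC';B)$, which contradicts the minimality of $\CC'$.
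\end{proof}

\noindent{\bf Proof of Theorem C.} Fix $X_0\in\partial E$ and consider the trajectory $E_t=e^{-t}(E-X_0)$. By (a), it is relatively compact in $L^1_{loc}$. Its limit set $\Gamma$ at $+\infty$ consists of minimizers which are contained in $\CC$ and have $0$ on their boundary. By (b), $\mathcal I[E_t]$ has a finite limit $\mathcal I_\infty$, and $\mathcal I=\mathcal I_\infty$ on $\Gamma$. Since $\Gamma$ is invariant under dilations, (b) shows that its elements are cones. By Proposition \ref{cones}, $\Gamma=\{\CC\}$. As $e^{-t}X_0\to0$, the theorem follows.\qed

\subsection{The foliation}

\noindent{\bf Proof of Theorem D.} {\it Step 1: a problem with two obstacles.} For small $\varepsilon>0$ let
$$G=\{F>\varepsilon\},\qquad H=\{Q>\varepsilon\},\qquad G^+=G\cup H .$$
Since $F=|X|^2Q$, we have $G^+=H$ in $B_1$ and $G^+=G$ outside $B_1$. Call a set admissible if it lies between $G$ and $G^+$. By the direct method there is an admissible $E=E_\varepsilon$ which minimizes $\Per(\cdot;B_1)$ among admissible sets. It also minimizes $\Per(\cdot;B_t)$ among them for each $t>1$.

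Let $t>1$. Since $tG\subset G$ and $tG^+\subset G^+$, the sets $E\cup tE$ and $t^{-1}(E\cap tE)$ are admissible. Also $tE\setminus E\subset B_1$. Thus \eqref{submod} in $B_t$ gives $L(tE\setminus E,E\setminus tE)=0$. The set $E\setminus tE$ contains $(G\setminus tG)\setminus B_t$, which has positive measure. Hence $tE\subset E$.

In the same way $L(OE\setminus E,E\setminus OE)=0$ for $O\in O(m)\times O(m)$. These two sets have the same finite measure, so $OE=E$.\smallskip

\noindent{\it Step 2: the obstacles are negligible near the origin.} Let $B=B_{1/2}$. We claim that
\begin{equation}\label{almost}
\Per(E;B)\le\Per(E';B)+\Lambda|E'\setminus E|\qquad\text{if }E\triangle E'\subset B,
\end{equation}
with $\Lambda$ independent of $\varepsilon$. We may assume that $\Per(E';B)<\infty$. Set $E''=E'\cup G$ and $A=E''\setminus G^+$, so that $A\subset E'\setminus E$. By Corollary \ref{onesided},
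$$\Per(E'';B)\le\Per(E';B),\qquad L(A,H)\le L\big(A,(H\cup A)^c\big).$$
Moreover $E''\setminus A\subset H\cup B_1^c$ and $(H\cup A)^c\subset(E'')^c\cup B_1^c$. Therefore
\begin{align*}
\Per(E''\setminus A;B)-\Per(E'';B)&=L(A,E''\setminus A)-L\big(A,(E'')^c\big)\\
&\le2L(A,B_1^c)\le\Lambda|A| .
\end{align*}
Since $E''\setminus A$ is admissible, \eqref{almost} follows.\smallskip

\noindent{\it Step 3: blow-up.} Let $d_\varepsilon$ be the essential distance from $0$ to $E_\varepsilon$. Then $\varepsilon^{1/2}\le d_\varepsilon\le\varepsilon^{1/4}$. The sets $\tilde E_\varepsilon=d_\varepsilon^{-1}E_\varepsilon$ satisfy \eqref{almost} in $B_{1/(2d_\varepsilon)}$ with the constant $\Lambda d_\varepsilon^s\to0$. Comparison with $\tilde E_\varepsilon\setminus B_R$ bounds $\Per(\tilde E_\varepsilon;B_R)$ for each $R$. Hence a subsequence converges in $L^1_{loc}$ to a set $E_*$.

Given $E'$ with $E'\triangle E_*\subset B_R$, we use $(E'\cap B_R)\cup(\tilde E_\varepsilon\setminus B_R)$ as a competitor. Its perimeter in $B_R$ tends to that of $E'$ by dominated convergence, since $L(B_R,B_R^c)<\infty$. Fatou's lemma then shows that $E_*$ is a minimizer.

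By \eqref{almost}, the density estimate (a) applies to $\tilde E_\varepsilon$ at a boundary point of norm $1$. Thus $|E_*|>0$. Furthermore $E_*\subset\CC\setminus B_1$, $E_*$ is $O(m)\times O(m)$-invariant, and $tE_*\subset E_*$ for $t>1$.\smallskip

\noindent{\it Step 4: smoothness.} Let $X_0=(x_0,y_0)\in\partial E_*$, so that $x_0\ne0$. By (a) and (b), $E_*$ has a tangent cone $\CC'$ at $X_0$, which is a nontrivial minimizer. The symmetries of $E_*$ make $\CC'$ invariant under the translations tangent to the orbit of $X_0$. The inclusions $tE_*\subset E_*$ give $\CC'+\tau X_0\subset\CC'$ for $\tau>0$.

If $y_0\ne0$, the orbit has dimension $N-2$, and $\CC'$ is a half-space by (d). If $y_0=0$, then $\CC'$ is also invariant under the rotations of $y$. Hence $\CC'=\{x\cdot x_0>\alpha|y|\}$ for some $\alpha\in\R$. If $\alpha\ne0$, this set or its complement is convex and is not a half-space, so the principal value in (c) does not vanish. Thus $\alpha=0$. By (d), $\partial E_*$ is smooth.\smallskip

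\noindent{\it Step 5: conclusion.} We have $E_*\ne\CC$, and $tE_*\ne E_*$ for $t>1$ because $E_*$ stays at a positive distance from $0$. By (c), $\partial E_*$ meets neither $\partial\CC$ nor $t\,\partial E_*$. So $\partial E_*\subset\CC$, and a ray meets $\partial E_*$ at most once.

Let $X\in\CC$. For small $t$ the point $tX$ lies outside $\overline{E_*}$. By Theorem C and the density estimate (a) for $E_*^c$, it lies in the interior of $E_*$ for large $t$. The ray through $X$ therefore meets $\partial E_*$.\qed

\subsection*{Open problems}

\noindent{\bf Problem 1.} The computations of \cite{DDW} indicate that some Lawson cones in $\R^7$ are stable for small $s$. Are they minimizers? Their opening depends on $s$, so they cannot be treated one Gaussian at a time.\medskip

\noindent{\bf Problem 2.} Is every minimizer $E\subsetneq\CC$ of positive measure a dilation of $E_*$? Theorem C gives the limit at infinity, but not the rate of convergence.\medskip

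\noindent{\bf Problem 3.} In \cite{BDG} the minimality of $\CC$ is accompanied by the construction of a non-flat entire minimal graph over $\R^8$. We have not constructed a fractional counterpart of this graph.

\begin{thebibliography}{99}

\bibitem{BFV} B. Barrios, A. Figalli, E. Valdinoci, Bootstrap regularity for integro-differential operators and its application to nonlocal minimal surfaces. {\it Ann. Sc. Norm. Super. Pisa Cl. Sci. 13}, 609--639 (2014).

\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, Minimal cones and the Bernstein problem. {\it Invent. Math. 7}, 243--268 (1969).

\bibitem{Ca} X. Cabr\'e, Calibrations and null-Lagrangians for nonlocal perimeters and an application to the viscosity theory. {\it Ann. Mat. Pura Appl. 199}, 1979--1995 (2020).

\bibitem{CRS} L. Caffarelli, J.-M. Roquejoffre, O. Savin, Nonlocal minimal surfaces. {\it Comm. Pure Appl. Math. 63}, 1111--1144 (2010).

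\bibitem{CS} L. Caffarelli, L. Silvestre, An extension problem related to the fractional Laplacian. {\it Comm. Part. Diff. Eq. 32}, 1245--1260 (2007).

\bibitem{CaV} L. Caffarelli, E. Valdinoci, Regularity properties of nonlocal minimal surfaces via limiting arguments. {\it Adv. Math. 248}, 843--871 (2013).

\bibitem{ChV} H. Chen, L. V\'eron, Singularities of fractional Emden's equations via Caffarelli-Silvestre extension. {\it J. Diff. Eq.} (2023).

\bibitem{DDW} J. D\'avila, M. del Pino, J. Wei, Nonlocal $s$-minimal surfaces and Lawson cones. {\it J. Differential Geom. 109}, 111--175 (2018).

\bibitem{DP} G. De Philippis, E. Paolini, A short proof of the minimality of Simons cone. {\it Rend. Semin. Mat. Univ. Padova 121}, 233--241 (2009).

\bibitem{FS} J.-C. Felipe-Navarro, T. Sanz-Perela, Uniqueness and stability of the saddle-shaped solution to the fractional Allen--Cahn equation. {\it Rev. Mat. Iberoam. 36}, 1887--1916 (2020).

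\bibitem{F5} A. Figalli, N. Fusco, F. Maggi, V. Millot, M. Morini, Isoperimetry and stability properties of balls with respect to nonlocal energies. {\it Comm. Math. Phys. 336}, 441--507 (2015).

\bibitem{HS} R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities. {\it J. Reine Angew. Math. 362}, 102--129 (1985).

\bibitem{MBO} B. Merriman, J. Bence, S. Osher, Motion of multiple junctions: a level set approach. {\it J. Comput. Phys. 112}, 334--363 (1994).

\bibitem{Pa} V. Pagliari, Halfspaces minimise nonlocal perimeter: a proof via calibrations. {\it Ann. Mat. Pura Appl. 199}, 1685--1696 (2020).

\bibitem{SV} O. Savin, E. Valdinoci, Regularity of nonlocal minimal cones in dimension 2. {\it Calc. Var. Part. Diff. Eq. 48}, 33--39 (2013).

\bibitem{Si} J. Simons, Minimal varieties in Riemannian manifolds. {\it Ann. of Math. 88}, 62--105 (1968).

\bibitem{SS} H. Simpson, S. Spector, Some monotonicity results for ratios of modified Bessel functions. {\it Quart. Appl. Math. 42}, 95--98 (1984).

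\bibitem{Wa} G. N. Watson, A Treatise on the Theory of Bessel Functions, 2nd ed. {\it Cambridge University Press} (1944).

\end{thebibliography}
\end{document}
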